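\documentclass[11pt,reqno]{amsart}
\usepackage[margin=1.1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{thmintro}{Theorem}
\renewcommand{\thethmintro}{\Alph{thmintro}}
\newtheorem{corintro}[thmintro]{Corollary}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem*{remark*}{Remark}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\HH}{\mathbb H}
\newcommand{\cR}{\mathcal R}
\newcommand{\cI}{\mathcal I}
\newcommand{\eps}{\varepsilon}
\newcommand{\Id}{\mathrm{Id}}

\title{Anosov extension of manifolds with convex boundary}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $\Sigma$ be a compact Riemannian manifold with convex boundary, of arbitrary dimension and topology. We prove that $\Sigma$ embeds isometrically into a closed manifold of the same dimension with Anosov geodesic flow if and only if its trapped set is hyperbolic and it can be slightly enlarged without conjugate points. If $\Sigma$ is negatively curved, the closed manifold can be chosen negatively curved. As an application, marked boundary rigidity reduces to marked length spectrum rigidity in every dimension.
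\end{abstract}
\maketitle

\section{Introduction}

We call a closed Riemannian manifold \emph{Anosov} when its geodesic flow is Anosov. An \emph{Anosov extension} of a compact Riemannian manifold $(\Sigma,g)$ with boundary is a closed connected Anosov manifold $(\Sigma^{ext},g^{ext})$ of the same dimension which contains an isometric copy of $\Sigma$. For an extension to exist, $\Sigma$ must be free of conjugate points, and its \emph{trapped set}, formed by the geodesics which stay in $\Sigma$ for all time, must be hyperbolic.

Chen, Erchenko and Gogolev \cite{CEG} constructed Anosov extensions when the boundary consists of strictly convex spheres, and indicated how to treat the boundary $S^1\times S^{n-2}$. This covers surfaces. Guedes Bonthonneau \cite{GB} showed that in dimension $n\ge3$ these boundaries occur only for balls and for tubes around a closed geodesic. He then settled the case of oriented $3$-manifolds with strictly convex boundary, using hyperbolic $3$-manifolds and Agol's separability theorem. For $n\ge 4$ he obtained noncompact extensions, and the existence of closed ones was left open.

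Our main result solves the problem in all dimensions. The boundary is only required to be \emph{convex}, that is, to have nonnegative second fundamental form. We say that $p\in\Sigma$ is \emph{conjugate to infinity} if some geodesic $\gamma\colon[0,\infty)\to\Sigma$ with $\gamma(0)=p$ carries a nonzero bounded Jacobi field which vanishes at $0$.

\begin{thmintro}\label{thmA}
Let $(\Sigma,g)$ be a compact smooth Riemannian manifold of dimension $n\ge2$, each component of which has nonempty convex boundary. The following are equivalent.
\begin{enumerate}
\item $(\Sigma,g)$ has an Anosov extension.
\item The trapped set of $\Sigma$ is hyperbolic, and $\Sigma$ lies in the interior of a Riemannian $n$-manifold (not necessarily complete) without conjugate points.
\item The trapped set of $\Sigma$ is hyperbolic, $\Sigma$ has no conjugate points, and no point of $\partial\Sigma$ is conjugate to infinity.
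\end{enumerate}
\end{thmintro}

\begin{remark*}
Condition (2) is the hypothesis with which the earlier proofs work. The earlier statements only ask for absence of conjugate points in $\Sigma$ itself, and (2) is then deduced from \cite[Lemma 2.3]{G17}; see \cite[Section 8]{CEG}. That lemma overlooks a borderline case. In Proposition~\ref{ex:ray} we construct a strictly convex annulus, with hyperbolic trapped set and no conjugate points, in which a boundary point is conjugate to infinity. Thus the last clause of (3) cannot be omitted, even for surfaces. It holds automatically if the trapped set is empty or the curvature is nonpositive. When the boundary is strictly convex, it also holds after an arbitrarily thin collar is removed. Convexity cannot be omitted either, by Proposition~\ref{ex:convex}.
\end{remark*}

The construction preserves negative curvature.

\begin{corintro}[Negatively curved extension]\label{corB}
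Every compact connected Riemannian manifold with convex boundary and negative sectional curvature embeds isometrically into a closed manifold of the same dimension with negative sectional curvature.
\end{corintro}

The \emph{marked boundary distance} of a metric on $\Sigma$ is the distance function of the universal cover, restricted to pairs of boundary points. Erchenko and Lefeuvre \cite{EL} related it to the marked length spectrum, assuming that Anosov extensions exist. We can now remove this assumption.

\begin{corintro}[From closed manifolds to domains]\label{corC}
Suppose that, for some finite $k$, Anosov metrics of class $C^k$ on closed $n$-manifolds are determined up to isometry by their marked length spectrum. Let $\Sigma$ be a compact connected oriented $n$-manifold, and let $g_1,g_2$ be metrics on $\Sigma$ with strictly convex boundary which satisfy condition (2). If they have the same marked boundary distance, then $g_1=\phi^*g_2$ for a diffeomorphism $\phi$ fixing $\partial\Sigma$ pointwise.
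\end{corintro}

\subsection{Outline of the proof of Theorem~\ref{thmA}}
We first show that (3) gives a uniform lower bound for the index form. Following the strategy of \cite{CEG}, with the warped collar of \cite{GB}, we then attach an end in which the curvature quickly becomes very negative. The lower bound survives in any compact manifold obtained by closing this end with very negative curvature.

The main step, Theorem~\ref{thm:close}, closes the end. We do not look for a hyperbolic manifold to glue to $\Sigma$. Instead we divide $\partial\Sigma$ into polytopes, as in Davis's reflection trick \cite{D}, and join finitely many copies of $\Sigma$ by products of these polytopes with faces of a right-angled arithmetic hyperbolic manifold.

This step is a variant of Ontaneda's Riemannian hyperbolization \cite{O}. The right-angled pieces are due to Charney and Davis \cite{CD}, and the use of wide collars and slowly varying metrics goes back to \cite{GT,FJ}. Hyperbolic extensions and the induction over faces are Ontaneda's. His relative construction, which involves a hypothesis on $h$-cobordisms of the cross-section (see \cite{B}), was used to close ends by Nguyen Phan \cite{NP}. We need no such hypothesis and use no result of \cite{O}. What makes a short proof possible is Lemma~\ref{lem:interp}, which alters the inner part of an almost hyperbolic end and leaves it unchanged near infinity.

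\subsection{Organization}
Section~\ref{sec:prelim} fixes notation, and Section~\ref{sec:app} derives the corollaries. Sections~\ref{sec:index} and~\ref{sec:collar} contain the estimates on the index form. The end is closed in Sections~\ref{sec:almost} and~\ref{sec:close}, and Theorem~\ref{thmA} is proved in Section~\ref{sec:main}. The appendices contain the division into polytopes and the two examples.

\section{Preliminaries}\label{sec:prelim}

We write $S=\partial\Sigma$, $\hat\Sigma=\Sigma\cup(S\times[0,\infty))$ and $\Sigma_T=\Sigma\cup(S\times[0,T])$. The coordinate on $[0,\infty)$ is $t$.

\subsection{The index form}
Geodesics are solutions of the geodesic equation, of unit speed unless stated otherwise. They may touch the boundary or run along it. For a perpendicular vector field $V$ along a geodesic segment $\gamma$, put
\[
\cI(V)=\int |V'|^2-\langle R(V,\dot\gamma)\dot\gamma,V\rangle .
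\]
If there are no conjugate points, $\cI$ is positive definite on the fields which vanish at the endpoints. We call a compact manifold \emph{coercive} if there is $c>0$ such that $\cI(V)\ge c\int|V|^2$ for all such fields along all geodesic segments. If $Y$ is a perpendicular Jacobi field and $\chi$ is a function such that $\chi Y$ vanishes at the endpoints, integration by parts gives
\begin{equation}\label{eq:cutoff}
\cI(\chi Y)=\int\chi'^2|Y|^2 .
\end{equation}

\begin{theorem}[Eberlein \cite{E}, Klingenberg \cite{K}]\label{thm:EK}
A closed Riemannian manifold is Anosov if and only if it has no conjugate points and no nonzero perpendicular Jacobi field is bounded on $\R$.
\end{theorem}

\subsection{The curvature operator and the shape operator}
Let $\cR$ be the curvature operator on bivectors, normalized so that $\cR=-\Id$ on $\HH^n$. For a metric $dt^2+g_t$, the shape operator of the levels is $A=\frac12g_t^{-1}\partial_tg_t$. Split the bivectors as $(\partial_t\wedge TS)\oplus\Lambda^2TS$. By the Riccati, Gauss and Codazzi equations, the two diagonal blocks and the off-diagonal block of $\cR$ are
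\begin{equation}\label{eq:blocks}
-A'-A^2,\qquad \cR^{g_t}-\Lambda^2A,\qquad \pm d^\nabla A .
\end{equation}
Here $d^\nabla A(X,Y)=(\nabla_XA)Y-(\nabla_YA)X$, with the connection of $g_t$. Multiplying $g_t$ by $f(t)^2$ adds $f'/f$ to $A$, divides $\cR^{g_t}$ by $f^2$, and divides the components of $d^\nabla A$ in orthonormal frames by $f$.

\subsection{Manifolds with corners}\label{sec:corners}
Let $F$ be a compact domain with corners. A \emph{rounding} of $F$ is obtained by choosing a vector field which points strictly outward along every facet, and pushing $\partial F$ along it to a smooth transverse hypersurface. Such fields form a convex set, and the diffeomorphism type of the rounding depends only on that of $F$. A radial field shows that the rounding of a convex polytope is a standard ball. The next lemma is proved in Appendix~\ref{app:corners}.

\begin{lemma}\label{lem:corners}
There is a compact manifold with corners $F$, with embedded facets $F_1,\dots,F_N$, whose rounding is diffeomorphic to $\Sigma$ and such that every nonempty face $F_I=\bigcap_{i\in I}F_i$, $I\ne\emptyset$, is diffeomorphic to a simple convex polytope of dimension $n-|I|$.
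\end{lemma}

Put $F_\emptyset=F$, let $E_I$ be the interior of $F_I$, and write $I+j$ for $I\cup\{j\}$. Embedded facets have compatible collars $F_j\times[0,1)$; see \cite{AM}. Let $\pi_j$ be the projection of the $j$th collar onto $F_j$, and let $x_j$ be the reciprocal of the collar coordinate, extended by $1$ outside the collar. Compatibility means that $\pi_j\pi_k=\pi_k\pi_j$ and $x_k\circ\pi_j=x_k$ for $k\neq j$. For $j\notin I$ we get a diffeomorphism
\begin{equation}\label{eq:collar}
(\pi_j,x_j)\colon E_I\cap\{x_j>1\}\to E_{I+j}\times(1,\infty).
\end{equation}
For $\lambda>1$, the set $\{z\in E_I: x_j(z)\le\lambda\text{ for all }j\notin I\}$ is diffeomorphic to $F_I$.

\section{Proofs of applications}\label{sec:app}

We use Theorem~\ref{thm:main}, which is a more precise form of the existence part of Theorem~\ref{thmA}.

\begin{proof}[Proof of Corollary~\ref{corB}]
If the curvature is at most $-c<0$, then $\cI(V)\ge c\int|V|^2$. So the manifold is coercive and Theorem~\ref{thm:main}(a) applies.
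\end{proof}

\begin{proof}[Proof of Corollary~\ref{corC}]
By \cite[Lemma 2.2]{EL}, after an isotopy fixing the boundary we may assume that $g_1$ and $g_2$ agree to infinite order on $\partial\Sigma$. Both metrics are coercive by Lemma~\ref{lem:interior} and Proposition~\ref{prop:coercive}. By Theorem~\ref{thm:main}(b) they extend to Anosov metrics on one closed connected oriented manifold, and the extensions coincide outside $\Sigma$. For metrics which admit such extensions, the corollary is \cite[Theorem 1.4]{EL}.
\end{proof}

\section{An index estimate for domains with hyperbolic trapped set}\label{sec:index}

Fix a compactly supported smooth function $\chi_1$ equal to $1$ on $[-1,1]$, and let $\chi_L(s)=\chi_1(s/L)$. Then $\int\chi_L'^2\to0$ as $L\to\infty$.

\begin{lemma}\label{lem:interior}
In a manifold without conjugate points, no interior point is conjugate to infinity.
\end{lemma}

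\begin{proof}
Let $Y\neq0$ be a bounded Jacobi field along $\gamma|_{[0,\infty)}$ with $Y(0)=0$. It is necessarily perpendicular. If $\gamma(0)$ is interior, prolong $\gamma$ to $[-\eta,\infty)$ and extend $Y$ by zero. Take a perpendicular field $W$ supported in $(-\eta,1)$ with $W(0)=Y'(0)$. By \eqref{eq:cutoff} and integration by parts,
\[
\cI(\chi_LY+\theta W)=\int\chi_L'^2|Y|^2-2\theta|Y'(0)|^2+\theta^2\cI(W).
\]
This is negative if we take $\theta>0$ small and then $L$ large, a contradiction.
\end{proof}

\begin{proposition}\label{prop:coercive}
A compact manifold which satisfies condition (3) of Theorem~\ref{thmA} is coercive. A closed coercive manifold is Anosov.
\end{proposition}

\begin{proof}
Assume (3). The lowest Dirichlet eigenvalue of $\cI$ is positive on every segment. Suppose that these eigenvalues $\mu_k$ tend to $0$ along segments $\gamma_k\colon[\alpha_k,\beta_k]\to\Sigma$. By the Poincar\'e inequality the lengths are bounded below. Choose eigenfields $V_k$ and shift the parameter so that
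\[
V_k''+R(V_k,\dot\gamma_k)\dot\gamma_k=-\mu_kV_k,\qquad \max|V_k|=|V_k(0)|=1 .
\]
Then $V_k''$, and hence $V_k'$, is uniformly bounded. A subsequence converges to a nonzero bounded perpendicular Jacobi field $Y$ along a geodesic in $\Sigma$. Its domain is a closed interval, $Y'$ is bounded, and $Y$ vanishes at each finite endpoint.

Two finite endpoints would be conjugate. A single finite endpoint would be conjugate to infinity, which is excluded by (3) and Lemma~\ref{lem:interior}. If the domain is $\R$, then $(Y,Y')$ is a bounded orbit of the linearized flow over the trapped set which is not tangent to the flow. This contradicts hyperbolicity.

A closed coercive manifold clearly has no conjugate points. If $Y$ is a bounded perpendicular Jacobi field on $\R$, then $c\int\chi_L^2|Y|^2\le\int\chi_L'^2|Y|^2\to0$, so $Y=0$. Now apply Theorem~\ref{thm:EK}.
\end{proof}

\section{A collar of very negative curvature}\label{sec:collar}

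\subsection{The setup and notation}
Let $(\Sigma,g)$ be coercive with constant $c$, and let its boundary be convex. In normal coordinates near $S$ we have $g=dt^2+g_t$ with $t\le0$. Fix any metric $h$ on $S$ and prolong $g_t$ smoothly to $t>0$ so that $g_t=h$ for $t\ge1$. This extends $g$ to $\hat\Sigma$. In this section $C$ denotes constants which depend only on this extension. Convexity gives
\begin{equation}\label{eq:A}
A\ge-C\min(|t|,1).
\end{equation}
Given $\kappa\ge1$ and $0<\delta<1/\kappa$, choose a smooth convex function $\varphi$ with $\varphi=0$ for $t\le0$ and $\varphi'=\kappa$ for $t\ge\delta$. Define $\tilde g=g$ on $\Sigma$, and
\[
\tilde g=dt^2+e^{2\varphi(t)}g_t\qquad\text{for }t\ge0 .
\]

\begin{proposition}\label{prop:collar}
If $\kappa$ is sufficiently large, and then $\delta$ is sufficiently small, the following holds.
\begin{enumerate}
\item[(a)] On $\{t\ge\delta\}$ the levels are strictly convex for $\tilde g$, and the sectional curvatures of $\tilde g$ are at most $-\kappa^2/2$. If $(\Sigma,g)$ is negatively curved, so is $(\hat\Sigma,\tilde g)$.
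\item[(b)] Let $M$ be a compact Riemannian $n$-manifold, possibly with boundary, which contains disjoint isometric copies of components of $(\Sigma_2,\tilde g)$. If the sectional curvatures outside these copies are at most $-\kappa^2/2$, then $M$ is coercive.
\end{enumerate}
\end{proposition}

\subsection{Upper bound on the curvature}
We identify orthonormal frames of $g$ and $\tilde g$ by rescaling the vectors tangent to $S$. By \eqref{eq:blocks}, the blocks of $\tilde\cR-\cR$ are
\[
-\varphi''-2\varphi'A-\varphi'^2,\qquad
(e^{-2\varphi}-1)\cR^{g_t}-\big[\Lambda^2(A+\varphi')-\Lambda^2A\big],\qquad
\pm(e^{-\varphi}-1)d^\nabla A .
\]
The bracket has eigenvalues $\varphi'(a_i+a_j)+\varphi'^2$, where the $a_i$ are the eigenvalues of $A$. Hence \eqref{eq:A} yields, for $t\ge0$,
\[
\tilde\cR\le\cR+C\min(\varphi,1)+C\varphi'\min(t,1)-\varphi'^2 .
\]
Therefore
\begin{equation}\label{eq:curv}
\tilde\cR\le\cR+C\kappa\delta\ \text{ on }\Sigma_\delta,\qquad
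\tilde\cR\le C\kappa-\kappa^2\ \text{ on }\{t\ge\delta\}.
\end{equation}
The shape operator on $\{t\ge\delta\}$ is $A+\kappa$, so (a) follows.

\subsection{The index estimate in the collar}
We prove (b). Let $\gamma$ be a $\tilde g$-geodesic segment in $\Sigma_\delta$, and let $(e_i)$ be a $\tilde g$-parallel orthonormal frame of $\dot\gamma^\perp$. Using the above identification and the curvature operator of $g$, set
\[
P_{ij}=\langle\cR(e_i\wedge\dot\gamma),e_j\wedge\dot\gamma\rangle,\qquad
Q(V)=\int|V'|^2-\langle PV,V\rangle .
\]
We have $\|P\|\le K_0:=\sup\|\cR\|$, a bound independent of $\kappa$ and $\delta$. By \eqref{eq:curv}, the index form of $\tilde g$ satisfies $\cI(V)\ge Q(V)-C\kappa\delta\int|V|^2$. Define $L$ by $\pi^2/L^2=c/4$.

\smallskip
\noindent\textbf{Step 1: Segments of length at most $L$.}
Fix $\kappa$. We claim that, for small $\delta$, we have $Q(V)\ge\frac{3c}4\int|V|^2$ on all such segments whenever $V$ vanishes at the endpoints.

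Suppose this fails on segments $\gamma_k$, with $\delta_k\to0$ and corresponding functions $\varphi_k$. Their lengths $\ell_k$ are bounded below by the Poincar\'e inequality, so we may assume that $\ell_k\to\ell>0$. Parametrize $\gamma_k$ on $[0,1]$ with constant speed. Put $t_k=t\circ\gamma_k$ and $f_k=\varphi_k'(t_k)\in[0,\kappa]$, with $f_k=0$ when $\gamma_k$ is in $\Sigma$. Along $\gamma_k$, the Christoffel symbols of $\tilde g$ and $g$ differ by at most $Cf_k$. So the $\gamma_k$ are bounded in $C^2$, and a subsequence converges in $C^1$ to a $C^{1,1}$ curve $\gamma$ in $\Sigma$.

We show that $\int f_k\to0$. Outside $Z=\gamma^{-1}(S)$ the functions $f_k$ tend to zero pointwise, so it suffices to integrate over $Z$. The function $t\circ\gamma$ vanishes on $Z$. Hence its first and second derivatives vanish almost everywhere on $Z$. It follows that $t_k'\to0$ almost everywhere on $Z$ and, by weak convergence of the second derivatives, that $\int_Zt_k''\to0$. The $\tilde g$-Hessian of $t$ is given by the shape operator $A+\varphi_k'$. So on $Z$, by \eqref{eq:A},
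\[
t_k''\ge(f_k-C|t_k|)(\ell_k^2-t_k'^2).
\]
Integrating over $Z$ gives $\int_Zf_k\to0$.

We can now pass to the limit in the integral form of the equations of geodesics and of parallel transport. Thus $\gamma$ is a $g$-geodesic in $\Sigma$ and, along a subsequence, the frames converge uniformly to a $g$-parallel frame. The matrices $P$ then converge uniformly to the curvature matrix of $\gamma$. Hence the lowest Dirichlet eigenvalue on $\gamma$ is at most $3c/4$, contrary to the choice of $c$.

\smallskip
\noindent\textbf{Step 2: Arbitrary segments.}
For $j\in\Z$ let $\zeta_j(s)=\cos(\pi s/L-\pi j/2)$ when $|s-jL/2|\le L/2$, and $\zeta_j(s)=0$ otherwise. Then $\sum\zeta_j^2=1$ and $\sum\zeta_j'^2=c/4$ almost everywhere. If $V$ vanishes at the endpoints, the usual localization identity and Step 1 give
\[
Q(V)=\sum_jQ(\zeta_jV)-\frac c4\int|V|^2\ge\frac c2\int|V|^2 .
\]
Since also $Q(V)\ge\int|V'|^2-K_0|V|^2$, we get $Q(V)\ge c_1\|V\|_{H^1}^2$ with $c_1=c_1(c,K_0)>0$.

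\smallskip
\noindent\textbf{Step 3: Arbitrary boundary values.}
There are $c_2,b>0$, depending only on $c$ and $K_0$, such that every $V$ on every segment $[\alpha,\beta]$ satisfies
\begin{equation}\label{eq:bdry}
Q(V)\ge 2c_2\int|V|^2-b\big(|V(\alpha)|^2+|V(\beta)|^2\big).
\end{equation}
To see this, let $\ell=\beta-\alpha$ and $\ell_0=(K_0+1)^{-1/2}$. If $\ell\le\ell_0$, multiply the inequality $\int|V|^2\le2\ell|V(\alpha)|^2+\ell^2\int|V'|^2$ by $K_0+1$. If $\ell>\ell_0$, write $V=V_0+W$, where $W$ has the boundary values of $V$ and decreases linearly to zero within distance $\ell_0/2$ of the endpoints. By Step 2,
\[
Q(V)\ge c_1\|V_0\|_{H^1}^2-(K_0+1)\big(2\|V_0\|_{H^1}\|W\|_{H^1}+\|W\|_{H^1}^2\big).
\]
Now \eqref{eq:bdry} follows from Young's inequality.

We choose $\kappa$ so large that $\kappa^2/2\ge b^2+b+1$. Then we choose $\delta$ so small that Step 1 applies and $C\kappa\delta\le c_2$. Thus \eqref{eq:bdry} holds for $\cI$, with $c_2$ in place of $2c_2$.

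\smallskip
\noindent\textbf{Step 4: Geodesics in $M$.}
Let $V$ be a perpendicular field along a segment in $M$ which vanishes at the endpoints, and extend $V$ by zero to $\R$. Divide the segment into visits to the copies of $\Sigma_\delta$ and the remaining gaps. By (a), the function $t$ has no local maximum along a geodesic in $\{\delta<t<2\}$. So a gap between two visits reaches $t=2$, and it has length at least $2$. If $s_0$ is an endpoint of a visit, then
\[
b|V(s_0)|^2\le\int b|V|^2+2b|V||V'|\le\int|V'|^2+(b^2+b)|V|^2,
\]
where we integrate over the unit interval adjacent to the visit at $s_0$. These intervals have disjoint interiors. On the gaps the integrand of $\cI$ is at least $|V'|^2+(b^2+b+1)|V|^2$. So the gaps absorb all the boundary terms in \eqref{eq:bdry}, and $\cI(V)\ge\min(c_2,1)\int|V|^2$. This proves Proposition~\ref{prop:collar}.\qed

\section{Almost hyperbolic metrics}\label{sec:almost}

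Let $g$ be a metric on a manifold $E$, and let $u\ge1$ be a smooth function. We call the pair $(g,u)$ \emph{$\eps$-hyperbolic} if, in operator norms,
\[
|\nabla u|^2=u^2-1,\qquad\|u^{-1}\nabla^2u-\Id\|\le\eps,\qquad\|\cR+\Id\|\le\eps .
\]
The model is $\HH^d$ with $u=\cosh r$, where $r$ is the distance to an origin. We write $du^2$ for $du\otimes du$.

\subsection{Hyperbolic extension}

\begin{lemma}\label{lem:ext}
Let $(g,u)$ be $\eps$-hyperbolic on $E$, and let $x$ be the coordinate on $\R$. The formulas
\[
\bar u=\sqrt{u^2+x^2},\qquad \bar g+d\bar u^2=g+du^2+dx^2
\]
define an $\eps$-hyperbolic pair on $E\times\R$, and $dx(\nabla\bar u)=x\bar u$.
\end{lemma}

\begin{proof}
Substitute $x=u\sinh s$. Then $\bar u=u\cosh s$ and $\bar g=g+u^2ds^2$. Hence $\nabla\bar u=\cosh s\,\nabla u+u^{-1}\sinh s\,\partial_s$, which gives both first order identities. The curvature operator of this warped product is block diagonal, with blocks $\cR$ on $\Lambda^2TE$ and $-u^{-1}\nabla^2u$ on $TE\wedge\partial_s$. The operator $\bar u^{-1}\nabla^2\bar u$ is block diagonal too, with blocks $u^{-1}\nabla^2u$ on $TE$ and $(1+|\nabla u|^2)/u^2=1$ on $\partial_s$.
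\end{proof}

Applying the lemma $k$ times, we see that the metric $g+u^2g_{\HH^k}$ on $E\times\HH^k$ satisfies $\|\cR+\Id\|\le\eps$.

\subsection{Interpolation between two ends}
In the next lemma it is essential that $\eps$ does not depend on the two metrics.

\begin{lemma}\label{lem:interp}
For every $\eps'>0$ there is $\eps=\eps(\eps',n)\in(0,\eps']$ with the following property. Let $S$ be any closed manifold of dimension less than $n$, and let $a\ge1$. Let $g^0,g^1$ be metrics of the form $dr^2+g_r$ on $S\times[a,\infty)$ which are $\eps$-hyperbolic with $u=\cosh r$. Then there is a metric of the same form, $\eps'$-hyperbolic with $u=\cosh r$, which equals $g^0$ near $r=a$ and $g^1$ for all large $r$.
\end{lemma}

\begin{proof}
Write such a metric as $dr^2+\sinh^2r\,h_r$ and put $B=\frac12h_r^{-1}\partial_rh_r$, so that $A=\coth r+B$. The operator $u^{-1}\nabla^2u-\Id$ vanishes on $\partial_r$ and equals $\tanh r\,B$ on $TS$. By \eqref{eq:blocks}, the blocks of $\cR+\Id$ are
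\[
-B'-2\coth r\,B-B^2,\qquad
\frac{\cR^{h_r}-\Id}{\sinh^2r}-\big[\Lambda^2(\coth r+B)-\coth^2r\big],\qquad
\pm\frac{d^\nabla B}{\sinh r},
\]
where tensors on $S$ are measured with $h_r$. Define
\[
\Delta(r)=\sup_S\max\Big\{\|B\|,\ \|B'\|,\ \frac{\|d^\nabla B\|}{\sinh r},\ \frac{\|\cR^{h_r}-\Id\|}{\sinh^2r}\Big\}.
\]
Since $r\ge1$, there is $C=C(n)$ such that the following holds for $\eps\le1$. An $\eps$-hyperbolic metric has $\Delta\le C\eps$, and a metric with $\Delta\le\eps$ is $C\eps$-hyperbolic.

Suppose that a smooth function $\psi$ satisfies
\begin{equation}\label{eq:delay}
a\le\psi(r)\le r,\qquad0\le\psi'\le2,\qquad|\psi''|\le1 .
\end{equation}
For the delayed family $r\mapsto h_{\psi(r)}$, the tensors $B$, $B'$ and $d^\nabla B$ become $\psi'B$, $\psi''B+\psi'^2B'$ and $\psi'd^\nabla B$, with $B$ and $B'$ evaluated at $\psi(r)$. Moreover $\sinh r\ge\sinh\psi(r)$. So the value of $\Delta$ at $r$ for the delayed family is at most $5\Delta(\psi(r))$.

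Let $h^0_r,h^1_r$ be the families of $g^0,g^1$. We build the new family in three stages. Choose $\psi_0$ satisfying \eqref{eq:delay}, equal to $r$ near $a$ and to a constant $a'$ for large $r$. Let $R$ be large, and use $h^0_{\psi_0(r)}$ on $[a,R]$.

On $[R,2R]$ use $(1-\sigma(r/R))h^0_{a'}+\sigma(r/R)h^1_{a'}$. Here $\sigma\colon[1,2]\to[0,1]$ is smooth, equal to $0$ near $1$ and to $1$ near $2$. This path of metrics does not depend on $R$, so $\Delta\to0$ uniformly on $[R,2R]$ as $R\to\infty$. Fix $R$ so that $\Delta\le\eps$ there.

On $[2R,\infty)$ use $h^1_{\psi_1(r)}$, where $\psi_1$ satisfies \eqref{eq:delay}, equals $a'$ near $2R$, and equals $r$ for large $r$. To obtain $\psi_1$, raise its derivative from $0$ to $2$, wait until the delay is almost made up, and lower the derivative to $1$.

The resulting family has $\Delta\le5C\eps$ everywhere, which proves the lemma.
\end{proof}

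\section{Closing the end}\label{sec:close}

\begin{theorem}\label{thm:close}
Let $\Sigma$ be a compact $n$-manifold with nonempty boundary. Suppose that $\hat\Sigma$ carries a metric which equals $dt^2+e^{2t}h$ for large $t$, and let $\eps>0$. Then there are $T\ge2$ and a closed Riemannian $n$-manifold $M$ such that $M$ contains a nonempty finite family of disjoint isometric copies of $\Sigma_T$, outside which its sectional curvatures lie in $[-1-\eps,-1+\eps]$.
\end{theorem}

We use the notation of Section~\ref{sec:corners}, and consider only those $I\subset\{1,\dots,N\}$ for which $E_I\neq\emptyset$.

\subsection{Compatible metrics on the faces}

\begin{lemma}\label{lem:faces}
There are $\lambda>1$, metrics $g_I$ on $E_I$, and smooth functions $u_I\ge1$ on $E_I$ with the following properties.
\begin{enumerate}
\item[(a)] For $j\notin I$, on $E_I\cap\{x_j>\lambda\}$ and in the coordinates \eqref{eq:collar},
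\begin{equation}\label{eq:compat}
u_I^2=u_{I+j}^2+x_j^2,\qquad g_I+du_I^2=g_{I+j}+du_{I+j}^2+dx_j^2 .
\end{equation}
\item[(b)] For $I\neq\emptyset$, the pair $(g_I,u_I)$ is $\eps$-hyperbolic.
\item[(c)] For some $T\ge2$, the subset $\{\max_jx_j\le\lambda\}$ of $E_\emptyset$ contains an isometric copy of $\Sigma_T$, outside which $(g_\emptyset,u_\emptyset)$ is $\eps$-hyperbolic.
\end{enumerate}
\end{lemma}

\begin{proof}
Put $\eps_n=\eps$, and let $\eps_{d-1}$ be the constant which Lemma~\ref{lem:interp} provides for $\eps'=\eps_d$. We construct the pairs by induction on $d=\dim E_I$, with $\eps_d$ in place of $\eps$. Increasing $\lambda$ does not affect what has already been achieved. For $d=0$ take $u_I=1$.

Let $d\ge1$. We use \eqref{eq:compat} to define a pair $(g,u)$ on $\Omega=\bigcup_{j\notin I}\{x_j>\lambda\}\subset E_I$. Where $x_j>\lambda$ and $x_k>\lambda$, the two definitions agree, because by induction both give
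\[
u^2=u_{I+j+k}^2+x_j^2+x_k^2,\qquad g+du^2=g_{I+j+k}+du_{I+j+k}^2+dx_j^2+dx_k^2 .
\]
By Lemma~\ref{lem:ext}, this pair is $\eps_{d-1}$-hyperbolic. The function $r=\operatorname{arcosh}u$ has unit gradient. Wherever $x_j>\lambda$, we have
\[
x_j\le\cosh r,\qquad dx_j(\nabla r)=x_j\coth r>1 .
\]
Thus $\nabla r$ points strictly out of $F'=\{x_j\le2\lambda\text{ for all }j\notin I\}\cong F_I$ along each facet. The flow lines starting on $\partial F'$ exist for all positive time, by the first inequality. They sweep out $E_I\setminus F'$, by the second.

Take $a\ge2$ larger than the maximum of $r$ on $\partial F'$. Each of these flow lines crosses the level $r=a$ exactly once. The crossing points form the boundary of a rounding of $F'$, and outside this rounding $g$ has the form $dr^2+g_r$ with $r\in[a,\infty)$.

By Lemma~\ref{lem:corners}, the rounding is a standard ball if $I\ne\emptyset$, and it is diffeomorphic to $\Sigma$ if $I=\emptyset$. By uniqueness of collars we can therefore identify $E_I$ with $\HH^d$, respectively with $\hat\Sigma$, so that for $r\ge a$ the flow lines are radial and $r$ is the distance to the origin, respectively the coordinate $t$. Let $g^0$ be the metric of $\HH^d$, respectively of $\hat\Sigma$. In the second case we take $T=a$ so large that $(g^0,\cosh t)$ is $\eps_{n-1}$-hyperbolic for $t\ge a$. This is possible by \eqref{eq:blocks}, since $A=\Id$ for large $t$.

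Define $g_I$ to be $g^0$ on the rounding and, outside it, the metric given by Lemma~\ref{lem:interp} with $g^1=g$. If $I\neq\emptyset$, let $u_I$ be the hyperbolic cosine of the distance to the origin. If $I=\emptyset$, let $u_I\ge1$ be any smooth function equal to $\cosh t$ for $t\ge a$. The pair $(g_I,u_I)$ agrees with $(g,u)$ outside a compact set. Hence (a), and for $I=\emptyset$ also (c), holds once $\lambda$ is increased.
\end{proof}

From now on $\lambda$ is fixed.

\subsection{An arithmetic chamber}
Equip $\R^{N+1}$, with basis $e_0,\dots,e_N$, with the form
\[
\langle w,w\rangle=-\sqrt2\,w_0^2+w_1^2+\dots+w_N^2 .
\]
Let $\mathcal C$ be the open cone of timelike vectors with $w_0>0$. On $\mathcal C$ put $|w|=\sqrt{-\langle w,w\rangle}$, so that $\HH^N=\{|w|=1\}$. Fix an integer $m>5\lambda$. Let $\Gamma$ be the group of matrices over $\Z[\sqrt2]$ which preserve the form and $\mathcal C$ and are congruent to the identity modulo $m$. It is classical that $\Gamma$ is torsion free and acts properly and cocompactly on $\HH^N$; see \cite{Bo,CD}. We call $v\in\Gamma e_i$, $1\le i\le N$, a \emph{root of type $i$}, and $v^\perp\cap\mathcal C$ a \emph{wall of type $i$}.

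\begin{lemma}\label{lem:walls}
Let $w\in\mathcal C$ with $|w|\ge1$. If $v\ne v'$ are roots with $|\langle w,v\rangle|\le2\lambda$ and $|\langle w,v'\rangle|\le2\lambda$, then they are orthogonal and have different types.
\end{lemma}

\begin{proof}
Splitting $v$ and $v'$ along $\R w\oplus w^\perp$ gives $|\langle v,v'\rangle|\le1+8\lambda^2$. If the types are $i$ and $j$, then $\langle v,v'\rangle=\delta_{ij}+m\alpha$ with $\alpha\in\Z[\sqrt2]$. The Galois conjugates $\bar v,\bar v'$ are unit vectors for a positive definite form, so $|\bar\alpha|\le2/m$. If $\alpha\ne0$, then $|\alpha\bar\alpha|\ge1$, and hence $|\langle v,v'\rangle|\ge m^2/2-1>1+8\lambda^2$. Therefore $\alpha=0$. If $i=j$, then $\bar v$ and $\bar v'$ have inner product $1$, which forces $v=v'$.
\end{proof}

In particular, the walls form a locally finite family. Choose a component of their complement whose closure contains $e_0$. Let $D$ be its closure in $\mathcal C$, and let $G\subset\Gamma$ be the stabilizer of $D$. A compact set meets only finitely many translates of $D$, so $(D\cap\HH^N)/G$ is compact. Put
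\[
y_j(w)=\min_{v\in\Gamma e_j}|\langle w,v\rangle|,\qquad
D_I=\{w\in D:\ y_j(w)=0\text{ if and only if }j\notin I\}.
\]
A point $w\in D_I$ lies on exactly one wall of each type $j\notin I$, and on no other wall. Let $\nu_j(w)$ be the unit normal of that wall which points towards $D$. These normals are mutually orthogonal. Near $w$, the set $D_I$ coincides with their orthogonal complement, a subspace of signature $(|I|,1)$. Note that $D_\emptyset/G$ is a nonempty finite union of rays.

\subsection{Gluing the pieces}

\begin{proof}[Proof of Theorem~\ref{thm:close}]
Let $G$ act on the second factor of $E_I\times D_I$, and define
\[
O_I=\big\{(z,w)\in E_I\times D_I:\ |w|=u_I(z),\ \ x_j(z)<2\lambda\ \ (j\notin I),\ \ y_i(w)>\lambda\ \ (i\in I)\big\}\big/G .
\]
This is an $n$-manifold without boundary. We equip it with the restriction of
\begin{equation}\label{eq:metric}
g_I+du_I^2+\langle dw,dw\rangle .
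\end{equation}
In the coordinates $(z,w/|w|)$ this form is locally $g_I+u_I^2g_{\HH^{|I|}}$. For $I\ne\emptyset$ its sectional curvatures lie in $[-1-\eps,-1+\eps]$, by Lemmas~\ref{lem:ext} and~\ref{lem:faces}(b). The piece $O_\emptyset$ consists of finitely many copies of $\{\max_jx_j<2\lambda\}\subset E_\emptyset$, and Lemma~\ref{lem:faces}(c) applies to each. So it suffices to glue the $O_I$, by isometries of open subsets, into a closed manifold in which each of them embeds.

\smallskip
\noindent\textbf{Step 1: The gluing maps.}
For $j\notin I$ define
\[
\tau_j\colon O_I\cap\{x_j>\lambda\}\to O_{I+j}\cap\{y_j<2\lambda\},\qquad
\tau_j(z,w)=\big(\pi_jz,\ w+x_j(z)\nu_j(w)\big).
\]
To check that the image is as stated, write $\nu=\nu_j(w)$ and $w_s=w+s\nu$ for $0\le s\le x_j(z)$. By \eqref{eq:compat},
\[
|w_s|^2=u_I(z)^2-s^2\ge u_{I+j}(\pi_jz)^2\ge1,
\]
and the first inequality is an equality at $s=x_j(z)$. Also $\langle w_s,\nu\rangle=s<2\lambda$. Suppose that a root $v\neq\pm\nu$ satisfies $|\langle w_s,v\rangle|\le2\lambda$ for some $s$. By Lemma~\ref{lem:walls}, its type is not $j$ and $\langle w_s,v\rangle$ does not depend on $s$. It follows that the segment stays in $D$, that $y_j(w_s)=s$, and that $\min(y_k(w_s),2\lambda)$ is constant for $k\ne j$. This is what we needed.

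Conversely, let $(z',w')$ lie in the target. Let $\nu$ be the unit normal, pointing towards $D$, of the unique wall which realizes $y_j(w')$. Put $w=w'-y_j(w')\nu$, and let $z$ be the point with coordinates $(z',y_j(w'))$ in \eqref{eq:collar}. The same argument shows that $(z,w)$ lies in the source. This defines the inverse of $\tau_j$.

The maps are $G$-equivariant. Since $\nu_j$ is locally constant and orthogonal to $D_I$, the second component $w'$ of $\tau_j$ satisfies $\langle dw',dw'\rangle=\langle dw,dw\rangle+dx_j^2$. By \eqref{eq:compat} and \eqref{eq:metric}, $\tau_j$ is an isometry. Finally $\tau_j\tau_k=\tau_k\tau_j$, because the collars are compatible and $\nu_k$ is constant along the segment $w_s$.

\smallskip
\noindent\textbf{Step 2: The quotient.}
Let $M$ be the quotient of $\bigsqcup O_I$ by the maps $\tau_j$. On $O_I$, let $\xi_k$ be the point of $[\lambda,2\lambda]$ nearest to $x_k(z)$ if $k\notin I$, and nearest to $y_k(w)$ if $k\in I$. By Step 1 the gluing maps preserve these functions, so they define a continuous map $\xi\colon M\to[\lambda,2\lambda]^N$.

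One of $\tau_k^{\pm1}$ is defined at a point exactly when $\lambda<\xi_k<2\lambda$. Since the maps commute, a point of $M$ has exactly one representative in each $O_J$ with
\[
\{k:\xi_k=2\lambda\}\subset J\subset\{k:\xi_k>\lambda\},
\]
and it has no other representatives. Hence each $O_I$ embeds in $M$ as an open subset. Two points with the same value of $\xi$ lie in a common $O_J$, and two points with different values are separated by $\xi$. So $M$ is Hausdorff.

Taking $J=\{k:\xi_k\ge3\lambda/2\}$, we see that $M$ is covered by the finitely many sets
\[
\{x_j\le3\lambda/2\ \ (j\notin J),\quad y_i\ge3\lambda/2\ \ (i\in J)\}\subset O_J .
\]
In the coordinates $(z,w/|w|)$, each of them is a closed subset of the product of a compact subset of $E_J$ with $(D\cap\HH^N)/G$. Therefore $M$ is compact.
\end{proof}

\section{Anosov extension}\label{sec:main}

\begin{theorem}\label{thm:main}
Let $(\Sigma,g)$ be compact and coercive, and suppose that each component has nonempty convex boundary. Then $(\Sigma,g)$ has an Anosov extension, which is orientable if $\Sigma$ is. Moreover:
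\begin{enumerate}
\item[(a)] If $g$ is negatively curved, then $g^{ext}$ can be chosen negatively curved.
\item[(b)] Let $\Sigma$ be connected, and let $g'$ be another coercive metric which agrees with $g$ to infinite order on $\partial\Sigma$. Then the extension can be chosen so that it remains Anosov when $g$ is replaced by $g'$.
\end{enumerate}
\end{theorem}

\begin{proof}
Suppose first that $\Sigma$ is connected, and take $\tilde g$ from Proposition~\ref{prop:collar}. In the coordinate $\kappa t$, the metric $\kappa^2\tilde g$ has the form required in Theorem~\ref{thm:close}. Shift this coordinate so that it vanishes at $t=2$, apply the theorem to $\Sigma_2$ with $\eps=1/2$, and scale back. We obtain a closed manifold $M$ which contains copies of $(\Sigma_2,\tilde g)$ and has curvature at most $-\kappa^2/2$ outside them. If $\Sigma$ is orientable, pass to the orientation cover, to which the copies lift. Keep one component which contains a copy. It is coercive by Proposition~\ref{prop:collar}(b), and hence Anosov by Proposition~\ref{prop:coercive}. Part (a) follows from Proposition~\ref{prop:collar}(a).

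For (b), choose $\kappa$ and $\delta$ by applying Proposition~\ref{prop:collar} to $(\Sigma,g)\sqcup(\Sigma,g')$, with the same family $g_t$, $t\ge0$, on both components. Part (b) of that proposition then still applies to $M$ after $g$ is replaced by $g'$ in one copy of $\Sigma$.

It remains to reduce the general case to the connected one. In the hyperbolic space of curvature $-\kappa^2$, fix two disjoint closed horoballs $H_1,H_2$ and a smooth convex domain $H\supset H_1\cup H_2$ such that the handle $H\setminus(H_1\cup H_2)$ is bounded. To find $H$, place the horoballs symmetrically in the Klein model. They are then coaxial ellipsoids of revolution, and we smooth the concave profile of their convex hull from above at its two junctions.

Choose the metric $h$ of Section~\ref{sec:collar} to be flat on an open subset of every component of $S$. For large $T$, the manifold $(\Sigma_T,\tilde g)$ is modeled on a horoball near arbitrarily large discs in each boundary component. So we can attach disjoint copies of the handle and join all the components of $\Sigma_T$. The result is a compact connected manifold with convex boundary which contains $\Sigma$. It is coercive by Proposition~\ref{prop:collar}(b). It is negatively curved if $\Sigma$ is, and it is orientable if $\Sigma$ is and the handles are attached along a tree. We apply the connected case to it.
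\end{proof}

\begin{proof}[Proof of Theorem~\ref{thmA}]
Closed invariant subsets of an Anosov flow are hyperbolic, so (1) implies (2) by Theorem~\ref{thm:EK}. Lemma~\ref{lem:interior} shows that (2) implies (3). Finally, (3) implies (1) by Proposition~\ref{prop:coercive} and Theorem~\ref{thm:main}.
\end{proof}

\appendix

\section{Dividing the boundary into polytopes}\label{app:corners}

We use a generic weighted Voronoi decomposition; compare \cite{BDG}.

\begin{proof}[Proof of Lemma~\ref{lem:corners}]
Fix a metric on $S$ and multiply it by a large constant $\Lambda$. Choose a maximal $1$-separated set $\{p_i\}$. Given weights $\omega_i\in[0,1]$, put
\[
q_i(p)=d(p,p_i)^2+\omega_i,\qquad q=\min_iq_i\le2 .
\]

Choose the weights independently and uniformly. Call a set of $n+1$ indices \emph{bad} if, at some point within distance $2$ of all the corresponding $p_i$, the corresponding $q_i$ differ by at most $\eta$. A ball of radius $2$ has an $\eta$-net of at most $C\eta^{1-n}$ points. At a given point, the $n+1$ values lie within $C\eta$ of each other with probability at most $C'\eta^n$. So a given set is bad with probability $O(\eta)$. Only sets of mutually nearby points can be bad, so each of these events shares weights with a bounded number of the others. For large $\Lambda$, all these bounds depend only on $n$. By the Lov\'asz local lemma \cite{ErL}, there is $\eta=\eta(n)>0$ for which the weights can be chosen with no bad set. We fix such weights.

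Let $V_i=\{q_i=q\}$, a subset of the closed ball of radius $\sqrt2$ about $p_i$. Inside the ball of radius $2$, it is defined by the inequalities $q_i-q_j\le0$ for those $j\ne i$ with $d(p_i,p_j)\le4$. We claim that, for large $\Lambda$, the constraints which vanish at any given point of $V_i$ have independent differentials there, and that every nonempty $V_i$ is diffeomorphic to a simple convex polytope, compatibly with the faces.

Suppose the claim fails along a sequence $\Lambda\to\infty$, and use normal coordinates at the offending point $p_i$. Along a subsequence, the nearby points and their weights converge. The functions $q_i-q_j$ then converge smoothly to affine functions $l_j$ on $\R^{n-1}$. These define a nonempty convex polytope $V$ in the closed ball of radius $\sqrt2$. Since no set is bad, at most $n-1$ of the $l_j$ vanish at any point of $V$. At a vertex, the differentials of the vanishing $l_j$ span, so they are independent. Every face contains a vertex, so independence holds at all points of $V$. For large $\Lambda$ it persists along the linear homotopy from $l_j$ to $q_i-q_j$. Ehresmann's argument now gives a diffeomorphism $V\to V_i$ compatible with the faces, a contradiction.

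Put $F=\Sigma\cup\{(p,t):0\le t\le q(p)\}\subset\hat\Sigma$. By the claim, $F$ is a manifold with corners. Its facets are the graphs of $q_i$ over the nonempty $V_i$, and all its proper faces are diffeomorphic to simple convex polytopes. The field $\partial_t$ points outward, and it shows that $\Sigma_3\cong\Sigma$ is a rounding of $F$.
\end{proof}

\section{Two examples without Anosov extension}

\begin{proposition}\label{ex:convex}
The flat manifold $\{x\in\R^3:1\le|x|\le2\}/\pm1$, whose inner boundary is not convex, satisfies conditions (2) and (3) but has no Anosov extension.
\end{proposition}

\begin{proof}
The trapped set is empty, and the manifold lies inside a larger flat one. An Anosov extension would have universal cover $\R^3$, and hence a torsion-free fundamental group. Our manifold has fundamental group $\Z/2$, so it would lift to a domain in $\R^3$. But it is not orientable.
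\end{proof}

\begin{proposition}\label{ex:ray}
There is an annulus with strictly convex boundary, hyperbolic trapped set and no conjugate points, in which a boundary point is conjugate to infinity.
\end{proposition}

\begin{proof}
We start with the annulus $\{|\rho|\le1\}$ in a hyperbolic cylinder $d\rho^2+\cosh^2\rho\,d\theta^2$. Let $\gamma$ be a ray which starts on the boundary with velocity $v_0$ and spirals to the core $\{\rho=0\}$. The function $\rho$ is strictly monotone along $\gamma$. In Fermi coordinates $(s,y)$ near $\gamma([0,3])$, replace the metric by
\[
dy^2+\big(\cosh y-a\,k(s)\,y^2\chi_1(y/\eta)\big)^2ds^2 .
\]
Here $k\ge0$ is a nonzero smooth function supported in $(1,2)$, and $\chi_1$ is as in Section~\ref{sec:index}. The ray $\gamma$ is still a geodesic, and the curvature along it is $K=-1+2ak$. For bounded $a$ and $\eta\to0$, these metrics have bounded curvature and converge in $C^1$ to the hyperbolic metric. This has the following consequence.
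\begin{itemize}
\item[$(*)$] If geodesic segments of bounded length converge, as $\eta\to0$, to a segment which is nowhere tangent to $\gamma([1,2])$, then $\int|K+1|\to0$ along them.
\end{itemize}

\noindent\textbf{Step 1: Choice of $a$.}
Let $\mathcal N$ be a small compact neighborhood of $v_0$ among the inward unit vectors on the boundary. Along the geodesic $\gamma_v$, $v\in\mathcal N$, put
\[
\mu(v)=\min\Big\{\int_0^3(f'^2-Kf^2)+f(3)^2:\ f(0)=0,\ \int_0^3f^2=1\Big\}.
\]
We have $\mu>0$ when $a=0$, and $\mu(v_0)<0$ for some large $a$ which does not depend on $\eta$. Fix an intermediate value of $a$ for which $\min_{\mathcal N}\mu=0$, and let $v_\eta$ be a minimizer. By $(*)$, $v_\eta\to v_0$ as $\eta\to0$.

Let $Y$ solve $Y''+KY=0$ along $\gamma_v$, with $Y(0)=0$ and $Y'(0)=1$. Since $\mu(v)\ge0$, we have
\begin{equation}\label{eq:robin}
Y>0\ \text{ on }(0,3],\qquad Y'(3)\ge-Y(3).
\end{equation}
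Indeed, cutting $Y$ off at a zero would give a minimizer with $f(3)=f'(3)=0$, which is impossible. The second inequality follows by taking $f$ proportional to $Y$. It is an equality for $v=v_\eta$.

\smallskip
\noindent\textbf{Step 2: The annulus.}
Near $\gamma([0,3])$ there is a local hyperbolic isometry which takes $\dot\gamma_{v_\eta}(3)$ to $\dot\gamma(3)$ and tends to the identity as $\eta\to0$. Move the perturbation, the set $\mathcal N$, and a boundary arc around the base points of $\mathcal N$ by this isometry. Join the moved arc to the rest of the boundary. For small $\eta$ we obtain an annulus with strictly convex boundary. The image of $v_\eta$ generates a ray which coincides with $\gamma$ for $s\ge3$, and there $Y(s)=Y(3)e^{3-s}$. So the initial point of this ray is conjugate to infinity. The circles $\{\rho=\mathrm{const}\neq0\}$ remain strictly convex. Hence the trapped set consists of the two orientations of the core, and it is hyperbolic.

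\smallskip
\noindent\textbf{Step 3: Absence of conjugate points.}
Suppose that, along a sequence $\eta\to0$, there are maximal geodesics $\sigma_\eta$ with conjugate points. Compactly supported functions satisfy $2\sup f^2\le\int(f'^2+f^2)$, so $\int|K+1|\ge2$ along $\sigma_\eta$. There is $T_0\ge3$, independent of $\eta$, such that a maximal geodesic can be in the perturbed region only within time $T_0$ of an endpoint. Indeed, from this region it reaches the boundary in bounded time in a direction in which $|\rho|$ does not decrease.

By $(*)$, after passing to a subsequence and possibly reversing time, the initial vector of $\sigma_\eta$ tends to $v_0$. So \eqref{eq:robin} holds along $\sigma_\eta$, and the length of $\sigma_\eta$ is infinite or tends to infinity. After time $3$ the curvature along $\sigma_\eta$ is $-1$, except possibly on a final segment of length $T_0$. Up to that segment, $Y$ stays positive and $Y'\ge-Y$.

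By Clairaut's relation, the final segment winds around the core in the same direction as $\gamma$. It ends on the boundary, so its limit could be tangent to $\gamma$ only by running along $\gamma$ backwards, which the direction of winding excludes. By $(*)$, $\int|K+1|\to0$ on this segment. The solution on it with initial data $(1,-1)$ therefore converges to $e^{-s}$ and stays positive. By Sturm comparison, so does $Y$. Thus $Y$ has no zero after time $0$, and by Sturm separation $\sigma_\eta$ has no conjugate points. This is a contradiction.
\end{proof}

\end{document}
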